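\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{mthm}[dfn]{Main Theorem}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{conj}[dfn]{Conjecture}
\newtheorem{add}[dfn]{Addendum}
\newtheorem{app}[dfn]{Application}
\newtheorem{ass}[dfn]{Assumption}
\newtheorem{ex}[dfn]{Example}

\def\proof{\par\medskip\noindent{\it Proof: }}
\def\qed{\hfill$\square$\par\medskip}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\Ga{\Gamma}
\def\ga{\gamma}
\def\La{\Lambda}
\def\M{{\cal M}}
\def\geo{\partial_{\infty}}
\def\tits{\partial_{Tits}}
\def\<{\langle}
\def\>{\rangle}

\begin{document}
\title{Higher rank rigidity for Hadamard spaces with a Morse flat}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.}
Let $X$ be a locally compact Hadamard space with a cocompact group of isometries, and suppose that every geodesic lies in a $k$-flat, $k\geq2$. Ballmann's Higher Rank Rigidity Conjecture predicts that $X$ is a symmetric space, a Euclidean building or a product. We prove this whenever $X$ has no flats of dimension $k+1$ and, for discrete groups, more generally whenever one $k$-flat is Morse. We assume neither a periodic flat nor the duality condition. An example shows that the group cannot be omitted, even for smooth manifolds.

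\tableofcontents

\section{Introduction}

\subsection{Main result, background and an application}

Symmetric spaces of noncompact type and Euclidean buildings of higher rank stand out among Hadamard spaces, i.e.\ complete CAT(0) spaces, by their abundance of flats. Leeb showed that they can be recognized at infinity:

\begin{thm}[\cite{Leeb}]
\label{leeb}
A locally compact, geodesically complete Hadamard space whose Tits boundary is a connected thick irreducible spherical building is a Riemannian symmetric space or a Euclidean building.
\end{thm}

To apply this theorem one must first find the building, and one expects that flats and symmetries alone produce it. We say that $X$ has {\em rank $\geq k$} if every geodesic (segment, ray or line) lies in a $k$-flat. We call $X$ {\em rigid} if it is a Riemannian symmetric space, a Euclidean building or a non-trivial metric product. An isometric action is {\em geometric} if it is properly discontinuous and cocompact. The following problem goes back to Ballmann, see \cite{BaBu}. We use the formulation in \cite{St2}.

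\begin{conj}[Higher Rank Rigidity]
\label{conj}
A locally compact Hadamard space of rank $\geq2$ with a geometric group action is rigid.
\end{conj}

For manifolds this is the theorem of Ballmann \cite{Ba85} and Burns-Spatzier \cite{BS}, see also \cite{EH}. In the singular case it is known for piecewise smooth 2-complexes and piecewise Euclidean 3-complexes \cite{BB95,BB00}, for cube complexes \cite{CS}, and for spaces without 3-flats \cite{Ricks,St3}. The closest earlier result in arbitrary rank is due to Stadler. A flat is {\em periodic} if a group of isometries of $X$ acts geometrically on it.

\begin{thm}[{\cite[Main Theorem]{St2}}]
\label{stadler}
Let $X$ be a locally compact Hadamard space of rank $\geq k\geq2$ with a geometric group action. If $X$ contains a periodic $k$-flat which does not bound a flat half-space, then $X$ is rigid.
\end{thm}

If the Tits boundary has dimension $k-1$, the periodic flat is the only symmetry he needs \cite[Theorem A]{St1}. Another line of work assumes instead the duality condition of Chen and Eberlein, that is, recurrence of the geodesic flow, together with a hypothesis on the flats \cite{OR,St4}. Both assumptions are hard to verify. The first is a form of the flat closing problem. The second follows for manifolds from the invariance of the Liouville measure, and is unknown in general. We do without either of them.

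\begin{dfn}
Let $X$ be a locally compact Hadamard space with cocompact isometry group. A flat $F\subset X$ is {\bf Morse} if no limit of a sequence of flats $\ga_jF$, $\ga_j\in Isom(X)$, bounds a flat half-space.
\end{dfn}

The term comes from \cite{HKS}. For a periodic flat the condition is the one in \ref{stadler}. Every flat of maximal dimension is Morse, because by cocompactness a flat half-space gives rise to a flat of the same dimension.

\begin{mthm}
\label{main}
Let $X$ be a locally compact Hadamard space of rank $\geq k\geq2$ with a geometric group action. If $X$ contains a Morse $k$-flat, then $X$ is rigid.
\end{mthm}

For flats of maximal dimension the group need not be discrete:

\begin{add}
\label{addendum}
Let $X$ be a locally compact Hadamard space of rank $\geq k\geq2$ with cocompact isometry group. If $X$ contains no $(k+1)$-flat, then $X$ is rigid.
\end{add}

Since every complete geodesic lies in a maximal flat, we obtain a characterization which refers only to the dimensions of flats:

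\begin{app}
Let $X$ be a locally compact, geodesically complete Hadamard space with cocompact isometry group. If all maximal flats in $X$ have the same dimension $\geq2$, then $X$ is a symmetric space, a Euclidean building or a non-trivial product.
\end{app}

The Main Theorem follows at once from \ref{stadler} and the next result, which solves the flat closing problem in this setting.

\begin{thm}
\label{closing}
Let $X$ be as in \ref{main}, and let $\Ga$ act geometrically on $X$. Then $X$ splits off a line, or it contains a Morse $k$-flat whose stabilizer in $\Ga$ acts cocompactly on it. In the second case $\Ga$ contains $\Z^k$.
\end{thm}

We do not settle \ref{conj} completely. What remains is to rule out spaces of rank $\geq k$ which contain no Morse $k$-flat for any such $k$. They would have maximal flats of different dimensions.

Singular examples show that some symmetry is needed in \ref{conj}, see \cite{BB99}. On the other hand, 3-manifolds of higher rank split without any assumption on their isometries \cite{BeS}. We add the following smooth example, which we have not found in the literature.

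\begin{ex}
\label{example}
There is an irreducible, non-symmetric Hadamard manifold of dimension $5$ in which every geodesic lies in a flat plane. Some of these planes do not bound a flat half-space.
\end{ex}

\subsection{Sketch of the argument}

Our first task is to find Weyl chambers at infinity. A generic line in a Morse flat $F$ has {\em necks}: places where every $k$-flat which runs along the line is pulled close to it. On a periodic flat all lines of generic direction have necks at bounded gaps. On an aperiodic flat the gaps may be unbounded. However, translations of $\R^k$ commute, and this lets us trade $F$ for a limit flat in which {\em one} line $c$ has necks at bounded gaps.

One such line suffices. A $k$-flat which joins a point far back on $c$ to a point roughly ahead drifts away from $c$ only slowly, and each neck pulls it back. So it follows $c$, and near the endpoints of $c$ the Tits boundary is a suspension (\ref{suspension}). This is where the rank hypothesis enters decisively. We deduce that a small ball in $\geo F$ is seen without distortion from every point of $X$. The maximal sets with this property are our chambers (section \ref{sec:chambers}). They play the role of the Weyl chambers in \cite{BBS}, and they lead directly to \ref{addendum}.

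For \ref{closing} we show by a minimax argument that chambers near a pair of opposite chambers are again opposite. An isometry $\ga$ which almost translates $F$ then has north-south dynamics on nearby chambers, as in Ballmann's closing lemma in rank one \cite[III.3]{Ba95}. A priori $\ga$ could also rotate $F$ slightly, and the errors would accumulate under iteration. This does not happen because a chamber has only finitely many symmetries. Hence $\ga$ translates a nearby Morse flat, and its centralizer acts cocompactly on that flat.

\section{Preliminaries}

Throughout, $X$ is a locally compact Hadamard space. General references are \cite[Part II]{BH} and \cite[section 2]{KL}.

\subsection{Angles and Busemann functions}

We write $\angle(\xi,\eta)$ for the Tits angle and $\angle_y(\xi,\eta)$ for the angle at a point $y\in X$. Convergence in $\geo X$ always refers to the cone topology. Up to additive constants, the Busemann function $b_\xi$ depends continuously on $\xi$.

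If $\rho$ is a ray asymptotic to $\xi$, the convex function $b_\eta\circ\rho$ has at $t>0$ the one-sided derivatives
\begin{equation}
\label{slopes}
\cos\angle_{\rho(t)}(\rho(0),\eta)\ \leq\ -\cos\angle_{\rho(t)}(\xi,\eta).
\end{equation}
Both increase to $-\cos\angle(\xi,\eta)$ as $t\to\infty$. If $\rho'$ is the ray from $y=\rho(0)$ to $\eta$, the comparison angle at $y$ of the triangle $y,\rho(t),\rho'(t')$ increases to $\angle(\xi,\eta)$ as $t,t'\to\infty$. If $\angle_y(\xi,\eta)=\angle(\xi,\eta)<\pi$, the two rays bound a flat sector.

\subsection{Flats and parallel sets}

We parametrize $k$-flats by isometric embeddings $f,g,\ldots:\R^k\to X$ and denote their images by $F,G,\ldots$. Such embeddings carry the topology of locally uniform convergence. The boundary map $\bar f:S^{k-1}\to\geo X$ depends continuously on $f$. The parallel set $P(F)$ is the union of all flats parallel to $F$. It is closed and convex, and splits as $F\times Y$, where $Y$ is the {\em cross section}. For $s\in S^{k-1}$ we let $P_f(s)$ be the parallel set of the line $t\mapsto f(ts)$. The following consequences of convexity will be used freely.

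\begin{itemize}
\item A $k$-flat in a tubular neighborhood of a $k$-flat $F$ is parallel to $F$.
\item If both endpoints of a line $c$ lie in $\geo G$, then $G\subset P(c)$.
\item If $\bar f=\bar g$ on $A\subset S^{k-1}$, then $d(f(a),g(a))\leq d(f(0),g(0))$ for all $a$ in the convex cone $cone(A)$ spanned by $A$.
\end{itemize}

The next lemma is a variant of Stadler's argument with intersecting parallel sets \cite[section 4.2]{St1}.

\begin{lem}
\label{generic}
For every $f$, the directions $s$ with $P_f(s)\neq P(F)$ lie in a countable union of proper linear subspaces of $\R^k$.
\end{lem}
\proof
For a subspace $V\subset\R^k$ put $P(V):=P(f(V))$. We claim that the nearest point projection onto $P_f(s)$ maps $P(V)$ into $P(V+\R s)$.

The distance from $P_f(s)$ is bounded, hence constant, on each flat parallel to $f(V)$. So such a flat projects to a parallel flat $f':V\to P_f(s)\cong\R\times Y$, parametrized at constant distance from $f|_V$. The $\R$-coordinates of $f'$ and $f|_V$ differ by a bounded affine function, that is, by a constant. Hence their $Y$-coordinates induce the same pseudometric on $V$. Sliding $f'(V)$ along the $\R$-factor therefore sweeps out a flat parallel to $f(V+\R s)$. This proves the claim.

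Cover $X\setminus P(F)$ by countably many balls $B$ with $k\cdot diam(B)<d(B,P(F))$. Suppose that one of them contains points $y_j\in P_f(s_j)$ for a basis $s_1,\dots,s_k$. Let $z_1=y_1$, and let $z_{j+1}$ be the projection of $z_j$ to $P_f(s_{j+1})$. Then
\[ d(z_{j+1},y_{j+1})\leq d(z_j,y_j)+diam(B), \]
and $z_k\in P(F)$ by the claim. This contradicts the choice of $B$. So for each $B$ the directions $s$ with $P_f(s)\cap B\neq\emptyset$ lie in a proper subspace.
\qed

\subsection{Incompressible sets}

Borrowing a term from \cite{GS}, we call $A\subset\geo X$ {\em incompressible} if $\angle_y(\xi,\eta)=\angle(\xi,\eta)$ for all $\xi,\eta\in A$ and all $y\in X$. By (\ref{slopes}), a pair $\{\xi,\eta\}$ is incompressible with angle $\alpha$ iff $b_\eta$ has constant slope $-\cos\alpha$ on all rays asymptotic to $\xi$. In particular, {\em a limit of incompressible pairs with angle $\alpha$ is again such a pair}.

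Let $C\subset S^{k-1}$ be closed and convex, with non-empty interior and without antipodal points. A {\em chamber} of shape $C$ is a Tits isometric embedding $\phi:C\to\geo X$ with incompressible image.

\begin{lem}
\label{chamberlemma}
Let $\phi$ be a chamber of shape $C$.

1.\ There is a 1-Lipschitz map $p_\phi:X\to\R^k$, unique up to a constant, such that $b_{\phi(v)}=-\<v,p_\phi\>+const$ for all $v\in C$. If $\bar g|_C=\phi$, then $p_\phi\circ g$ is a translation.

2.\ Let $\ell$ be a line with $\ell(+\infty)=\phi(v)$ for an interior point $v$ of $C$. Then $\ell$ lies in a unique $k$-flat $G$ with $\phi(C)\subset\geo G$, and $P(\ell)=P(G)$.
\end{lem}
\proof
1.\ Consider a geodesic segment in $X$. At all but countably many of its points $y$, the functions $b_{\phi(v)}$ are differentiable along it for a countable dense set of $v\in C$. Let $w^\pm$ be the two directions of the segment at such a point. By continuity,
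\[ h(v):=\cos\angle_y(w^+,\phi(v))=-\cos\angle_y(w^-,\phi(v)) \qquad\hbox{for all $v\in C$.}\]
Extend $h$ homogeneously to $cone(C)$. By incompressibility, $cone(C)$ embeds as a convex subset into the tangent cone at $y$. There $-h$ and $h$ are restrictions of the Busemann functions of $w^+$ and $w^-$. Both are convex, so $h$ is linear. If $h(v)=\cos\theta$ at an interior point $v\in C$, then the spherical gradient of $h$ at $v$ has length $\leq\sin\theta$. Thus $h$ has norm $\leq1$. Integration along segments yields $p_\phi$. The last assertion is clear.

2.\ The rays from a point to $\phi(C)$ span flat sectors in pairs, so their union is isometric to $cone(C)$. For the points $\ell(-t)$ these cones increase with $t$. Since $v$ is an interior point, their union is a $k$-flat $G$. Any flat with the required properties contains these cones, whence uniqueness. Now apply the construction to any line parallel to $\ell$. The resulting flat has the same boundary map as $G$ on $C\cup\{-v\}$. This set spans $\R^k$ as a convex cone, so the two flats are parallel. Thus $P(\ell)\subset P(G)$, and the other inclusion is obvious.
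\qed

We give the space of chambers of shape $C$ the topology of pointwise convergence. It is the same as locally uniform convergence of the maps $p_\phi$ modulo constants, and hence metrizable.

\subsection{Recurrence of flats}

Let $\Ga$ act cocompactly on $X$ by isometries. The group $\Ga\times\R^k$ acts on parametrized $k$-flats, with $a\in\R^k$ sending $f$ to $f(a+\cdot)$. The action of $\Ga$ alone is cocompact, so every non-empty closed invariant set contains a minimal one. Fix such a minimal set $\M$. We call $f\in\M$ {\em $s$-recurrent} if there are $t_j\to\infty$ and $\ga_j\in\Ga$ with
\begin{equation}
\label{rec}
\ga_j^{-1}f(t_js+\cdot)\longrightarrow f .
\end{equation}
In this case $\ga_j^{-1}\bar f\to\bar f$.

\begin{lem}
\label{recurrence}
1.\ Each $f\in\M$ is $s$-recurrent for a residual set of directions $s$.

2.\ Let $s$ be a direction and $U\subset\M$ a non-empty open set. Then there are $f\in U$ and $L>0$ such that every interval of length $L$ contains a time $t$ with $f(ts+\cdot)\in\Ga U$.

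3.\ For each $s$, the $s$-recurrent elements are residual in $\M$.
\end{lem}
\proof
Let $H\subset\R^k$ be a subspace and $\M'$ a minimal set for $\Ga\times H$. If an open set $U$ meets $\M'$, then finitely many $H$-translates of $\Ga U$ cover $\M'$, by cocompactness. So for some $L$ and all $f\in\M'$, the open set $\{a\in H:f(a+\cdot)\in\Ga U\}$ meets every ball of diameter $L$ in $H$.

For 1 take $H=\R^k$. Given a neighborhood $U$ of $f$ and a number $N$, the directions of return vectors of length $>N$ are open and dense in $S^{k-1}$. Intersect countably many of these sets.

For 2 take $H=\R s$ and a minimal set $\M'\subset\M$ for $\Ga\times H$. Since translations commute, all $\R^k$-translates of $\M'$ are minimal as well. Their union is invariant, hence dense in $\M$, so one of them meets $U$.

The elements of these translates are $s$-recurrent and dense, and $s$-recurrence is a $G_\delta$-condition. This gives 3.
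\qed

\section{Lines with necks}

\begin{ass}
\label{standing}
$X$ has rank $\geq k\geq2$ and contains a Morse $k$-flat. The group $\Ga$ acts cocompactly on $X$ by isometries.
\end{ass}

This assumption remains in force until the end of section \ref{sec:closing}. We choose the minimal set $\M$ in the orbit closure of a parametrized Morse flat. Then no flat in $\M$ bounds a flat half-space. Consequently there is a constant $D$ such that, for all $f\in\M$, the parallel set $P(F)$ lies in the closed neighborhood $N_D(F)$. Otherwise flats in $\M$ would bound wider and wider flat slabs, and a limit of their translates would bound a half-space.

\begin{dfn}
A direction $s$ is {\bf thin} for $f\in\M$ if $P_f(s)\subset N_D(F)$. It is {\bf regular} if it is thin for some $f\in\M$.
\end{dfn}

If $s$ is thin for $f$, then $\geo P_f(s)=\geo F$, and every $k$-flat in $P_f(s)$ is parallel to $F$ at distance $\leq D$. With $s$, also $-s$ is thin. By \ref{generic}, for each $f$ all directions outside a countable union of proper subspaces are thin.

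\begin{lem}
\label{thinrec}
If $s$ is regular, then it is thin for some $s$-recurrent $f\in\M$.
\end{lem}
\proof
For $j\geq1$ consider the set of all $f\in\M$ for which $P_f(s)$ contains a point $y$ with $d(y,f(0))\leq j$ and $d(y,F)\geq D+1/j$. It is closed. So the $f$ for which $s$ is thin form a $G_\delta$-set. This set is invariant and non-empty, hence dense. Now use part 3 of \ref{recurrence}.
\qed

\begin{dfn}
A line $c$ has a {\bf $T$-neck} at time $t$ if every $k$-flat with distance $\leq D+2$ from both $c(t-T)$ and $c(t+T)$ has distance $<D+1$ from $c(t)$.
\end{dfn}

By local compactness, having a $T$-neck at time $0$ is an open condition on $c$.

\begin{lem}
\label{necks}
Let $s$ be regular. Then there are $T,L\geq1$ and $f\in\M$ such that the line $t\mapsto f(ts)$ has a $T$-neck in every interval of length $L$.
\end{lem}
\proof
Let $s$ be thin for $f_0\in\M$ and put $c(t)=f_0(ts)$. Suppose that $c$ has no $T$-neck at time $0$ for arbitrarily large $T$. In the limit we find a $k$-flat $G$ with $c\subset N_{D+2}(G)$ and $d(c(0),G)\geq D+1$. But then $G\subset P_{f_0}(s)$, so $G$ is parallel to $F_0$ at distance $\leq D$, which is absurd. Hence $c$ has a $T$-neck at time $0$ for some $T\geq1$. Apply part 2 of \ref{recurrence} to the open subset of $\M$ defined by this condition.
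\qed

The following is the key observation.

\begin{prop}
\label{suspension}
Let $c$ be a line with a $T$-neck in every interval of length $L$, where $T,L\geq1$. Put $r=1/(2L+2T)$ and $\xi^\pm=c(\pm\infty)$. Then
\[ \angle(\eta,\xi^+)+\angle(\eta,\xi^-)=\pi \]
for all $\eta\in\geo X$ with $\angle(\eta,\xi^+)\leq r$.
\end{prop}
\proof
Let $\La\geq6(L+T)$, and let $z$ be the point at distance $\La$ from $c(0)$ on the ray to $\eta$. Then $d(z,c(\La))\leq r\La$. Choose a $k$-flat $G$ containing $c(-\La)$ and $z$, and consider the convex function
\[ \delta(t)=d(c(t),G),\qquad t\in[-\La,\La]. \]
It satisfies $\delta(-\La)=0$ and $\delta(\La)\leq r\La$. So it is non-decreasing, and on $[-\La,\La/2]$ its slope is at most $2r=1/(L+T)$.

Suppose that $\delta(t_0)=D+1$ for some $t_0\leq\La/3$. The slope bound gives $t_0\geq-\La+T$. Pick a neck at a time $t\in[t_0,t_0+L]$. Then $[t-T,t+T]\subset[-\La,\La/2]$ and
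\[ \delta(t-T)\leq\delta(t+T)\leq\delta(t_0)+1=D+2 .\]
The neck forces $\delta(t)<D+1=\delta(t_0)$, contradicting monotonicity.

Thus the four points $z$, $c(-\La)$, $c(0)$, $c(\La/3)$ lie within distance $D+1$ of the flat $G$. Rescale their mutual distances by $1/\La$ and let $\La\to\infty$. They subconverge to a Euclidean configuration in which the last three points lie on a line in this order. Hence the comparison angles at $c(0)$ between $z$ and $c(-\La)$ and between $z$ and $c(\La/3)$ add up to $\pi$ in the limit. Their limits are the two Tits angles in question.
\qed

\section{Weyl chambers}
\label{sec:chambers}

\subsection{Construction}

For directions $s,s'$, the set of all $f\in\M$ such that $\{\bar f(s),\bar f(s')\}$ is incompressible is closed and invariant. By minimality it is empty or all of $\M$. So the closed set
\[ I(s):=\{s'\in S^{k-1}:\ \{\bar f(s),\bar f(s')\}\hbox{ is incompressible}\} \]
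does not depend on $f\in\M$. This allows us to use a different flat for each of its properties.

\begin{lem}
\label{unitgradient}
Suppose that $s$ is thin for $f\in\M$ and that (\ref{rec}) holds. Let $g$ be any $k$-flat with $\bar g(s)=\bar f(s)$, and let $\zeta\in\geo F$. Then the functions $b_\zeta\circ g(t_js+\cdot)$ subconverge, modulo constants, to an affine function whose gradient has length $1$.
\end{lem}
\proof
The rays $f(ts)$ and $g(ts)$ are asymptotic. So $\ga_j^{-1}g(t_js+\cdot)$ subconverges to a flat $g_\infty$ contained in $P_f(s)$. It is parallel to $F$, and therefore $\zeta\in\geo G_\infty$. Since $\ga_j^{-1}\zeta\to\zeta$, the limit function is $b_\zeta\circ g_\infty$.
\qed

\begin{prop}
\label{open}
If $s$ is regular, then $I(s)$ is a neighborhood of $s$.
\end{prop}
\proof
Take $f$ as in \ref{necks} and $r$ as in \ref{suspension}, and put $\xi^\pm=\bar f(\pm s)$. Let $s'$ be a direction with $\angle(s,s')<r$ which is thin for $f$ and for which $f$ is $s'$-recurrent. By \ref{generic} and \ref{recurrence}, such directions are dense in the $r$-ball around $s$. So it suffices to prove $s'\in I(s)$. Every point of $X$ lies in a $k$-flat $g$ with $\bar g(s')=\bar f(s')$. We are done if we show that $\xi^+\in\geo G$ for each such flat.

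The asymptotic slopes of the convex functions $b_{\xi^\pm}\circ g$ are the convex, positively homogeneous functions
\[ \sigma^\pm(v)=-|v|\cos\angle\big(\xi^\pm,\bar g(v/|v|)\big) \]
on $\R^k$. The set $W=\{v:\sigma^+(v)<-|v|\cos r\}$ is an open convex cone containing $s'$. By \ref{suspension} we have $\sigma^++\sigma^-=0$ on $W$. Hence $\sigma^+$ is linear on $W$.

Apply \ref{unitgradient} to the direction $s'$ and to $\zeta=\xi^+$. It shows that subgradients of $b_{\xi^+}\circ g$ at the points $t_js'$ subconverge to a unit vector $q$. Every subgradient is bounded above by $\sigma^+$ as a linear form, so $\<q,\cdot\>\leq\sigma^+$. Moreover $\<q,s'\>=\sigma^+(s')$, because the slopes along the ray $ts'$ tend to $\sigma^+(s')$. Since $\sigma^+$ is linear on $W$, it equals $\<q,\cdot\>$ there.

The function $\<q,\cdot\>$ decreases along the shortest arc in $S^{k-1}$ from $s'$ to $-q$. So this arc cannot reach the boundary of $W$, and $\sigma^+(-q)=-1$. This means that $\bar g(-q)=\xi^+$.
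\qed

\begin{prop}
\label{chambers}
Let $s$ be regular. Then $I(s)$ is convex and $\bar f(I(s))$ is incompressible for all $f\in\M$. The boundary of $I(s)$ lies in a countable union of great hyperspheres.
\end{prop}
\proof
Choose $f$ as in \ref{thinrec}. Let $g$ be any $k$-flat with $\bar g(s)=\bar f(s)$, and let $\zeta\in\bar f(I(s))$. Then $b_\zeta\circ g$ has the same constant slope on all lines in direction $s$. So the functions in \ref{unitgradient} do not depend on $j$, up to constants. Hence $b_\zeta\circ g$ is itself affine with unit gradient, and $\zeta\in\geo G$.

The flats $G$ under consideration cover $X$. Thus $\bar f(I(s))$ is the intersection of their ideal boundaries, and this intersection is convex and incompressible. By minimality, incompressibility holds for all $f\in\M$.

If $s'\in I(s)$, it follows that $I(s)\subset I(s')$. If $s'$ is also regular, then $I(s')=I(s)$ by symmetry, and $s'$ is an interior point by \ref{open}. So the boundary of $I(s)$ contains no regular directions, and \ref{generic} applies.
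\qed

\begin{lem}
\label{finite}
Suppose that $X$ does not split off a line, and let $s$ be regular. Then $I(s)$ contains no antipodal points, and its stabilizer in $O(k)$ is finite.
\end{lem}
\proof
If a pair with angle $\pi$ is incompressible, then $X$ is the union of the lines joining it and so splits off a line. This proves the first assertion.

Call a great hypersphere a {\em wall} if it contains a non-empty open subset of $\partial I(s)$. By \ref{chambers} and Baire's theorem, there are countably many walls, and they cover a dense subset of $\partial I(s)$. Hence the convex body $I(s)$ is an intersection of hemispheres bounded by walls. Since it contains no antipodes, the normals of the walls span $\R^k$. The stabilizer of $I(s)$ is a compact Lie group which permutes these countably many normals. Its identity component fixes them and is therefore trivial.
\qed

\subsection{Flats of maximal dimension: Proof of \ref{addendum}}

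Take $\Ga=Isom(X)$. Since there are no $(k+1)$-flats, all $k$-flats are Morse, and $\tits X$ has dimension $k-1$ by \cite[Theorem C]{Kleiner}. Let $s$ be thin for $f\in\M$, and put $c(t)=f(ts)$ and $\xi^\pm=\bar f(\pm s)$. By \ref{open}, $I(-s)$ contains the $r$-ball around $-s$ for some $r\in(0,\pi/2)$. We claim that the Tits ball of radius $r$ around $\xi^+$ lies in $\geo F$.

Let $0<\alpha:=\angle(\eta,\xi^+)<r$. In a CAT(1) space of dimension $m$, every point has an antipode in every round $m$-sphere \cite[Lemma 2.1]{BL}. Applied to the space of directions at $\xi^+$, this lets us extend the Tits geodesic $\eta\xi^+$ inside $\geo F$ to an antipode $\hat\eta$ of $\eta$. Then $\{\hat\eta,\xi^-\}$ is incompressible with angle $\alpha$.

Let $\rho$ be a ray asymptotic to $\eta$. By (\ref{slopes}) we have $\angle_{\rho(t)}(\rho(0),\hat\eta)\to0$. Hence $\angle_{\rho(t)}(\rho(0),\xi^-)\to\alpha$ and, again by (\ref{slopes}), $\angle(\eta,\xi^-)=\pi-\alpha$. So $b_\eta\circ c$ has the same asymptotic slope at both ends and is affine. The flat sectors spanned by $\xi^+$ and $\eta$ at the points of $c$ then fill a half-plane bounded by $c$. Thus $\eta\in\geo P_f(s)=\geo F$, as claimed.

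Now we can use \cite[Theorem 3.2]{St1}, which rests on Lytchak's rigidity theorem \cite{Lytchak}: {\em If a locally compact Hadamard space has rank $\geq k$, and if its Tits boundary has dimension $k-1$ and contains an open ball isometric to a ball in $S^{k-1}$, then the Tits boundary is a spherical building.}

If $\tits X$ is a non-trivial join, then $X$ is a product by \cite[Proposition 2.3.7]{KL}, because $X$ is geodesically complete. Otherwise $\tits X$ carries a thick irreducible building structure \cite[section 3]{KL}, and \ref{leeb} applies.
\qed

\section{Closing up a flat}
\label{sec:closing}

\begin{ass}
In addition to \ref{standing}, the action of $\Ga$ is geometric and $X$ does not split off a line.
\end{ass}

Fix a regular direction $s$ and an $s$-recurrent $f\in\M$ for which $s$ is thin. Let $t_j,\ga_j$ be as in (\ref{rec}). We put
\[ o=f(0),\quad c(t)=f(ts),\quad C^\pm=I(\pm s),\quad \phi=\bar f|_{C^+},\quad\psi=\bar f|_{C^-},\quad E=2D+1 .\]
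By \ref{open}, \ref{chambers} and \ref{finite}, $\phi$ and $\psi$ are chambers. We say that a flat $g$ {\em joins} chambers $\psi'$ and $\phi'$ of shapes $C^-$ and $C^+$ if $\bar g|_{C^-}=\psi'$ and $\bar g|_{C^+}=\phi'$. The set $C^-\cup C^+$ spans $\R^k$ as a convex cone, so flats joining the same chambers are parallel.

\subsection{Opposite chambers}

\begin{lem}
\label{stillthin}
Let $G_j$ be $k$-flats containing lines which converge to a line parallel to $c$. Then $P(G_j)\subset N_E(G_j)$ for large $j$.
\end{lem}
\proof
Otherwise infinitely many $G_j$ have a parallel flat at distance exactly $E$. In the limit we obtain two parallel $k$-flats in $P(c)$ at distance $2D+1$. But both are parallel to $F$ at distance $\leq D$.
\qed

\begin{prop}
\label{opposite}
There are closed neighborhoods $U^+$ of $\phi$ and $U^-$ of $\psi$ with the following properties.

1.\ Any $\psi'\in U^-\cap\Ga\psi$ and $\phi'\in U^+\cap\Ga\phi$ are joined by a flat $g$ with $d(g(0),o)\leq E$.

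2.\ If $g$ joins chambers in $U^-$ and $U^+$, and if $d(g(0),o)\leq E$, then $P(G)\subset N_E(G)$.
\end{prop}
\proof
For small neighborhoods, part 2 follows from \ref{stillthin}. For part 1, consider sequences $\phi_n\to\phi$ in $\Ga\phi$ and $\psi_n\to\psi$ in $\Ga\psi$. We have to join $\psi_n$ to $\phi_n$ for large $n$, and we may pass to subsequences. We normalize all Busemann functions and the maps $p_n:=p_{\phi_n}$ to vanish at $o$, and put $\eta_n=\psi_n(-s)$.

\medskip\noindent
{\em Step 1: A connecting line.}
Let $K$ be a closed ball in $\R^k$ with center $s$ and radius $\epsilon$, contained in the interior of $cone(C^+)$. For $y\in X$ and $v\in K$ define
\[ \Theta_n(y,v)=b_{\eta_n}(y)-\<v,p_n(y)\>=b_{\eta_n}(y)+|v|\,b_{\phi_n(v/|v|)}(y). \]
This function is convex in $y$ and affine in $v$. The convex functions $\Psi_n=\max_{v\in K}\Theta_n(\cdot,v)$ converge locally uniformly to
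\[ \Psi=b_{c(-\infty)}+b_{c(+\infty)}+\epsilon|p_\phi|\ \geq0 .\]
The zero set of $\Psi$ is $P(c)\cap p_\phi^{-1}(0)$. It contains $o$. Since $P(c)\subset N_D(F)$ and $p_\phi\circ f=id$, it lies in the closed $2D$-ball around $o$. Hence, for large $n$, $\Psi_n$ attains its minimum at a point $y_n$ with $d(y_n,o)\leq E$, and the $y_n$ subconverge to a point of $P(c)$.

We apply Ky Fan's minimax theorem \cite[Theorem 2]{Fan}. It gives $\max_v\inf_y=\inf_y\max_v$ for functions which are continuous and concave in a variable $v$ ranging over a compact convex set, and convex-like in $y$. The last condition means that each convex combination of two functions $\Theta_n(y,\cdot)$ dominates a third one, and it holds by convexity along geodesics. We obtain $v_n\in K$ with
\[ \inf_y\Theta_n(y,v_n)=\Psi_n(y_n)\geq\Theta_n(y_n,v_n) .\]
So $y_n$ minimizes $\Theta_n(\cdot,v_n)$. Let $\theta$ be the angle at $y_n$ between $\eta_n$ and $\phi_n(v_n/|v_n|)$. Differentiating along the rays to these two points gives
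\[ -1-|v_n|\cos\theta\geq0 \qquad\hbox{and}\qquad -\cos\theta-|v_n|\geq0 .\]
Therefore $|v_n|=1$ and $\theta=\pi$. We have found a line $\ell_n$ through $y_n$ from $\eta_n$ to $\phi_n(v_n)$. The only antipode of $c(-\infty)$ in $\geo F$ is $\phi(s)$. So $v_n\to s$, and the $\ell_n$ subconverge to a line parallel to $c$.

\medskip\noindent
{\em Step 2: A connecting flat.}
By \ref{chamberlemma} there is a flat $g_n$ containing $\ell_n$ with $g_n(0)=y_n$, $\bar g_n|_{C^+}=\phi_n$ and $P(\ell_n)=P(G_n)$. By \ref{stillthin}, the cross section of $P(G_n)$ is bounded for large $n$. So the flat through $\ell_n$ which \ref{chamberlemma} assigns to $\psi_n$ is parallel to $G_n$, and hence equal to it. Thus $\psi_n=\bar g_n\circ\rho_n$ on $C^-$ for some $\rho_n\in O(k)$. Any limit of the $g_n$ is parallel to $F$ and has the boundary map $\phi$ on $C^+$. It follows that $\bar g_n\to\bar f$ and $\rho_n\to id$.

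\medskip\noindent
{\em Step 3: There is no rotation.}
Fix a large $n$ and write $\phi_n=\beta\phi$ with $\beta\in\Ga$. The flats $\beta^{-1}g_n$ and $f$ have bounded distance on $cone(C^+)$. The cones $-t_js+cone(C^+)$ exhaust $\R^k$. So the flats $\ga_j^{-1}\beta^{-1}g_n(t_js+\cdot)$ subconverge, as $j\to\infty$, to a flat at bounded distance from $f$, whose boundary map is $\bar f$. Since $\bar g_n(\rho_nC^-)$ is incompressible, so is $\bar f(\rho_nC^-)$.

For large $n$ the set $\rho_nC^-$ contains $-s$, and therefore $\rho_nC^-\subset I(-s)=C^-$. An isometric self-embedding of a compact space is onto, so $\rho_n$ stabilizes $C^-$. By \ref{finite}, $\rho_n=id$ for large $n$. Thus $g_n$ joins $\psi_n$ and $\phi_n$.
\qed

\subsection{Dynamics on chambers}

\begin{lem}
\label{northsouth}
For large $j$, the element $\ga=\ga_j$ and the time $t=t_j$ satisfy
\[ \ga(U^+\cap\Ga\phi)\subset U^+,\qquad \ga^{-1}(U^-\cap\Ga\psi)\subset U^- .\]
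Moreover, for all $\phi'\in U^+\cap\Ga\phi$,
\begin{equation}
\label{progress}
|p_{\ga\phi'}(\ga o)-p_{\ga\phi'}(o)-ts|\leq2E+1 .
\end{equation}
\end{lem}
\proof
We use the following remark twice. If flats $h_j$ have uniformly bounded distance from $f$ on balls which exhaust $\R^k$, then $\bar h_j\to\bar f$.

For large $j$ we have $\ga^{-1}\psi\in U^-$ and $d(\ga o,f(ts))\leq1$. Given $\phi'\in U^+\cap\Ga\phi$, let $g$ join $\ga^{-1}\psi$ and $\phi'$ as in \ref{opposite}. The flat $h=\ga g(\cdot-ts)$ joins $\psi$ and $\ga\phi'$, and $d(h(ts),\ga o)\leq E$. Since $\bar h=\bar f$ on $C^-$, we get
\[ d(h(a),f(a))\leq E+1\qquad\hbox{for all } a\in ts+cone(C^-). \]
These cones exhaust $\R^k$ as $j\to\infty$. So $\ga\phi'\to\phi$ uniformly in $\phi'$, which gives the first inclusion. Also $d(h(0),o)\leq E+1$. Since $p_{\ga\phi'}$ is 1-Lipschitz and $p_{\ga\phi'}\circ h$ is a translation, (\ref{progress}) follows.

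Given $\psi'\in U^-\cap\Ga\psi$, let $g$ join $\psi'$ and $\phi$ as in \ref{opposite}. Then $d(g(a),f(a))\leq E$ on $cone(C^+)$. So $\ga^{-1}g(ts+\cdot)$ stays within distance $E$ of $\ga^{-1}f(ts+\cdot)$ on $-ts+cone(C^+)$. By (\ref{rec}) and the remark, $\ga^{-1}\psi'\to\psi$ uniformly in $\psi'$.
\qed

\subsection{Proof of \ref{closing} and of the main result \ref{main}}

Fix $\ga$ and $t$ as in \ref{northsouth}. We take $t$ so large that all directions $v$ within angle $\arcsin((2E+1)/t)$ of $s$ satisfy $\pm v\in int(C^\pm)$. The chambers $\phi_n=\ga^n\phi$ and $\psi_n=\ga^{-n}\psi$ lie in $U^+$ and $U^-$ for all $n\geq0$. Let $g_{m,n}$ be a flat joining $\psi_m$ and $\phi_n$ with $d(g_{m,n}(0),o)\leq E$.

\medskip\noindent
{\em A flat along the orbit.}
For $|i|\leq n$, the flat $\ga^ig_{n+i,n-i}$ joins $\psi_n$ and $\phi_n$. So it is parallel to $G_{n,n}$, and by part 2 of \ref{opposite} its distance from $G_{n,n}$ is at most $E$. Hence $d(\ga^io,G_{n,n})\leq2E$.

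Choose a subsequence along which $g_{n,n}\to g$ and $g_{n,n+1}\to g'$, and put $\phi_\infty=\bar g|_{C^+}$. Then
\begin{equation}
\label{twoflats}
\bar g'|_{C^+}=\ga\phi_\infty\qquad\hbox{and}\qquad\bar g'|_{C^-}=\bar g|_{C^-} .
\end{equation}
The whole orbit $\{\ga^io\}$ lies in $N_{2E}(G)$. Since $U^\pm$ are closed, part 2 of \ref{opposite} also gives $P(G)\subset N_E(G)$.

\medskip\noindent
{\em The axis of $\ga$.}
For $n>i$ we have
\[ p_{\phi_n}(\ga^{i+1}o)-p_{\phi_n}(\ga^io)=p_{\phi_{n-i}}(\ga o)-p_{\phi_{n-i}}(o). \]
By (\ref{progress}), this vector lies within distance $2E+1$ of $ts$. The same then holds for the increments of $p_{\phi_\infty}$ along the orbit. In particular the orbit is unbounded. Elements of $\Ga$ are semisimple \cite[II.6.10]{BH}, so $\ga$ is axial.

Its axes stay at bounded distance from $G$ and hence are parallel to a line $\ell=g(\R v)$. Here $v$ is the limit of the directions of $p_{\phi_\infty}(\ga^io)$ as $i\to\infty$. By the choice of $t$ we have $\pm v\in int(C^\pm)$. Part 2 of \ref{chamberlemma} now shows that
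\[ P(\ell)=P(G)\cong\R^k\times Y\qquad\hbox{with $Y$ compact.} \]
The $k$-flats in $P(\ell)$ are the layers $\R^k\times\{y\}$. Let $F'$ be the layer over the circumcenter of $Y$. It does not bound a flat half-space, and it is preserved by every isometry which preserves $P(\ell)$.

\medskip\noindent
{\em The element $\ga$ translates $F'$.}
Since $\ga$ fixes the endpoints $\bar g(\pm v)$ of $\ell$, (\ref{twoflats}) gives $\bar g'(\pm v)=\bar g(\pm v)$. So $G'\subset P(\ell)$, and $G'$ is parallel to $G$. The boundary maps of these two flats agree on $C^-$, hence everywhere. Thus $\ga\phi_\infty=\phi_\infty$. It follows that $\ga$ fixes an open subset of the sphere $\geo F'$ pointwise, and so the entire sphere. Therefore $\ga$ acts on $F'$ as a translation, and $F'$ lies in the set $Min(\ga)$ of points of minimal displacement.

\medskip\noindent
{\em The centralizer.}
For a geometric action, the centralizer of $\ga$ acts cocompactly on $Min(\ga)$ \cite[Theorem 3.2]{Ruane}. It preserves $P(\ell)$ and hence $F'$, so it acts geometrically on $F'$. Thus $F'$ is periodic and Morse. By Bieberbach's theorem, $\Ga$ has a subgroup which is an extension of $\Z^k$ by a finite group, and so it contains $\Z^k$. This proves \ref{closing}.
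\qed

\noindent{\em Proof of \ref{main}:}
If $X$ splits off a line, it is a non-trivial product because $k\geq2$. Otherwise \ref{closing} supplies the periodic flat required in \ref{stadler}.
\qed

\section{A smooth example: Proof of \ref{example}}

Choose three pairwise disjoint closed half-planes $H_1,H_2,H_3$ in the hyperbolic plane $\mathbb H^2$. Let $h:\R\to[1,\infty)$ be smooth with $h=1$ on $(-\infty,0]$ and $h''>0$ on $(0,\infty)$. The functions
\[ w_i=h\big(d(\cdot,\mathbb H^2\setminus H_i)\big) \]
are smooth and convex. Each $w_i$ equals $1$ outside $H_i$ and has positive definite Hessian in the interior of $H_i$. Let $M$ be $\mathbb H^2\times\R^3$ with the complete metric
\[ g_{\mathbb H^2}+w_1^2\,dy_1^2+w_2^2\,dy_2^2+w_3^2\,dy_3^2 .\]
Near any point at most one $w_i$ is non-constant. So $M$ is locally the product of $\R^2$ with a warped product $Q_i=\mathbb H^2\times_{w_i}\R$. By the formulas of Bishop and O'Neill \cite{BO}, $M$ has nonpositive curvature, the $w_i$ are convex on $M$, and $Q_i$ has negative curvature over the interior of $H_i$.

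\medskip\noindent
{\em Every geodesic lies in a flat plane.}
Let $c$ be a complete geodesic. If the convex function $w_i\circ c$ exceeds $1$ somewhere, then it does so on a half-line. The three sets $\{w_i\circ c>1\}$ are disjoint, so they cannot all contain a half-line. Hence $c$ lies in $\{w_l=1\}$ for some $l$. Along this set the field $\partial/\partial y_l$ is parallel. If $c$ is not tangent to it, then the translates of $c$ in the $y_l$-direction fill a flat plane. If $c$ is tangent to it, then $c$ lies over a single point of $\mathbb H^2$. At least two of the $w_i$ equal $1$ there, and the corresponding coordinate plane through $c$ is a flat.

\medskip\noindent
{\em $M$ is irreducible and not symmetric.}
Parallel transport along $\mathbb H^2\times\{0\}$ preserves the tangent planes of $\mathbb H^2$ and the unit fields $e_i=w_i^{-1}\partial/\partial y_i$. Over the interior of $H_i$ the curvature operators span the orthogonal Lie algebra of $T\mathbb H^2\oplus\R e_i$. These three algebras generate $so(5)$, so $M$ is irreducible. It contains an open subset of $\mathbb H^2\times\R^3$, which an irreducible symmetric space cannot.

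\medskip
Finally, take a geodesic in $\mathbb H^2\times\{0\}$ which passes through the interiors of $H_1$ and $H_2$. Its only parallel Jacobi fields are the combinations of its velocity field and $e_3$. So the flat plane containing it does not bound a flat half-space.
\qed

\end{document}
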